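# The optimal bound for coherences on the Brown–Peterson spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far the multiplication on the Brown–Peterson spectrum $BP$ can be refined in Robinson's filtration of an $E_\infty$ operad. At an odd prime $p$, $BP$ has an $n$-stage structure exactly when $n\le 2p^3+2p^2-2$. At the prime $2$ it has one exactly when $n\le 24$. The obstruction at odd primes is new. It also shows that neither $BP$ nor $BP\langle m\rangle$ with $m\ge3$ is an $E_{2p+6}$ ring spectrum.

## 1 Introduction

The coherence of the multiplication on $BP$ has been measured in two ways. The first uses little cubes. Basterra and Mandell [BM] proved that $BP$ is $E_4$. Lawson [La1] at $p=2$ and Senger [Se] at odd primes proved that it is not $E_{2p^2+4}$. To our knowledge these bounds have not been improved; see [Su] for a recent account.

The second uses Robinson's $n$-stages [Ro1, Ro2]. Richter [Ri] constructed a $(2p^2+2p-2)$-stage structure by showing that the earlier obstruction groups vanish, and left open whether the next group contains an actual obstruction. An $E_k$-structure only provides a $(k+1)$-stage, so [BM] does not improve her bound. We find the exact value.

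**Theorem 1.1.** *The spectrum $BP$ at the prime $p$ has an $n$-stage structure if and only if*
$$n\le 2p^3+2p^2-2\quad(p\text{ odd}),\qquad\qquad n\le 24\quad(p=2).$$

For $p=2,3,5$ this replaces Richter's $10,22,58$ by $24,70,298$. At odd primes the final obstruction is a multiple of $v_3^2$, whereas Senger's is a multiple of $v_4$. This lowers the little cubes bound from quadratic to linear in $p$.

**Theorem 1.2.** *For odd $p$, the Postnikov section $\tau_{\le 4(p^3-1)}BP$ has no $E_{2p+6}$-structure. Hence neither $BP$ nor any form of $BP\langle m\rangle$ with $m\ge 3$ has one.*

In particular $BP\langle3\rangle$ is not $E_\infty$ at any odd prime, which answers a question of [Se] at these primes. We do not determine the exact little cubes bound. At odd primes it now lies between $4$ and $2p+5$.

Sections 2–4 reduce Theorem 1.1 to a question about formal groups. One has to choose a $p$-typical coordinate on the quotient by a subgroup of order $p$, in such a way that dividing by $(\mathbb Z/p)^2$ in two steps gives a result independent of the intermediate subgroup. We solve this in Section 5 and prove Theorem 1.2 in Section 6.

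The description of power operations by isogenies is due to Quillen [Qu] and Ando [An]. It was applied to $BP$ in [JN, La1, Se]. The role of Steinberg summands below is modelled on Rezk's Koszul complex [Re]. At $p=2$ our final obstruction has the same degree and coefficient $v_4$ as Lawson's, and we regard that case of the upper bound as a version of his theorem. He also listed a possible obstruction with coefficient $v_3^2$ at $p=2$ [La2].

## 2 Some background on stages

Everything is $p$-local. We put $q=2p-2$, use the Hazewinkel generators $v_i$, and write $Q_i$ for the Milnor primitives. Set
$$K=p^2+2p+2\quad(p\text{ odd}),\qquad K=11\quad(p=2).$$
The bound in Theorem 1.1 is then $Kq+2$.

Robinson's operad has spaces $E\Sigma_m\times T_m$, where $T_m$ is a space of trees. An *$n$-stage structure* is an action of the subspaces $(E\Sigma_m)^{(n-m)}\times T_m$ which respects composition where this makes sense. The multiplication is required to have a homotopy unit.

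**Lemma 2.1.** *A spectrum $E$ has an $n$-stage structure if and only if there is a map of non-unital $\infty$-operads $\mathrm{Com}\to\tau_{\le n-3}\mathrm{End}(E)$ whose multiplication has a homotopy unit.*

*Proof.* The space $T_m$ is the cone on the partition complex $\Pi_m$, a wedge of $(m-3)$-spheres. So the passage from $(n-1)$-stages to $n$-stages attaches free operad cells of dimension $n-2$ [Ri, §4; Ro2]. An $n$-stage is therefore an action of the $(n-2)$-skeleton of a cellular $E_\infty$ operad. The spaces of this skeleton are $(n-3)$-connected, which gives one implication. Conversely, the fibres of $\mathrm{End}(E)\to\tau_{\le n-3}\mathrm{End}(E)$ are $(n-3)$-connected, so we can lift over all cells of the skeleton. ∎

We use the setting of [PV]. Consider additive presheaves of spectra on finite spectra, with the Day convolution. The functor $\nu X=\tau_{\ge0}\mathrm{map}(-,X)$ is symmetric monoidal. Write $X[i,i')=\tau_{[i,i')}\nu X$. Then $X\mapsto X[0,d)$ is a symmetric monoidal functor to $\mathbb S[0,d)$-modules. If $X$ has even cells and finite type, and $Y$ has even homotopy, then
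$$\mathrm{map}(\nu X,Y[i,i'))=\tau_{[i,i')}\mathrm{map}(X,Y)\qquad(i\ge0).$$

Call a commutative $\mathbb S[0,d)$-algebra structure on $BP[0,d)$ a *$d$-structure*. Homotopy units rigidify [Lu, §5.4.4]. So by Lemma 2.1, **$BP$ has an $n$-stage structure if and only if it has an $(n-2)$-structure.** We may assume that the underlying multiplication is the standard one. Indeed, a $p$-typical orientation gives a ring map from the standard $BP$, and it is an equivalence because $H^*BP$ is cyclic over the Steenrod algebra.

Let $A$ be a $d$-structure with cotangent complex $\mathbb L$, and put $H^s(J)=\pi_{-s}\mathrm{map}_A(\mathbb L,J)$. We need three standard facts [Lu, §7.4; PV; Ro1; Ro2].

**(O1)** For $d<d'\le2d$, the map $\mathbb S[0,d')\to\mathbb S[0,d)$ is a square-zero extension. Lifts of $A$ to a $d'$-structure are the nullhomotopies of a natural obstruction class in $H^2(BP[d,d'))$.

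**(O2)** The operad $\mathrm{Com}$ is built by coning off $\Pi_m$ in arity $m$ for each $m$. Accordingly $\mathbb L$ has a natural filtration $\mathbb L^{\le m}$ with quotients $A\otimes(\Lambda_m\otimes A^{\otimes m})_{h\Sigma_m}$. Here $\Lambda_1=S^0$ and $\Lambda_m=\Sigma\Pi_m^\diamond$, with $\diamond$ denoting unreduced suspension. Nullhomotopies of the obstruction on $\mathbb L^{\le m}$ are lifts of the operations of arity at most $m$.

**(O3)** $H^s(BP[i,i+1))=H\Gamma^{s+i,-i}(BP_*BP|BP_*;BP_*)$. This vanishes unless $q$ divides $i$.

Thus a $(kq+1)$-structure extends uniquely to a $(k+1)q$-structure, and only the layers $J_k=BP[kq,kq+1)$ matter. Richter's calculation [Ri, §6] gives $H^2(J_k)=0$ for $1\le k\le p+1$.

## 3 The obstruction groups

Let $R=MU\wedge BP$ and let $r\colon R\to BP$ be the standard ring map. The coordinates $x$ from $BP$ and $x_0$ from $MU$ are related by $x=\sum b_ix_0^{i+1}$. The elements $t_j=b_{p^j-1}$ are polynomial generators of $R_*$ over $MU_*$, and $r(t_j)=0$. We use their images as generators of $BP_*BP$.

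Let $\bar\rho$ be the real reduced permutation representation and put $W_m=(\Lambda_m\wedge S^{\bar\rho})_{h\Sigma_m}$. We quote the following.

**(W1)** $W_m$ is contractible unless $m=p^s$. The spectrum $W_{p^s}$ has its bottom cell in dimension $2p^s-2$ and is a summand of $\Sigma^sB(\mathbb Z/p)^s_+$. Also $W_p\simeq\Sigma B\Sigma_p$ [AD, MP].

**(W2)** For $s\ge2$, $H^*(W_{p^s};\mathbb F_p)$ is free over the exterior algebra on $Q_0,Q_1$ [Mi, AM].

**(W3)** Let $V=(\mathbb Z/p)^s$, and let $\mathcal T\subset\Pi_{p^s}$ be the Tits building, formed by the partitions of $V$ into cosets. Then $W_{p^s}$ is a retract of $(\Sigma\mathcal T^\diamond\wedge S^{\bar\rho})_{hV}$ [AD].

The Euler class of $\bar\rho$ is not a zero divisor in $H^*(V;\mathbb F_p)$. So (W3) shows that $H^*(W_{p^s};\mathbb F_p)$ injects into the cohomology of $(\Sigma\mathcal T^\diamond)_{hV}$, with image in the multiples of that Euler class.

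For $J=BP[i,i')$ put
$$M_m(J)=\prod_{j\ge1}\mathrm{map}\bigl(W_m,\ \tau_{[i,i')}\Sigma^{-m|t_j|}BP\bigr).$$

**Proposition 3.1.** *Let $A$ be a $d$-structure with $d\ge q$, and let $i'-i\le\min(d,mq)$. There are maps $\phi_m\colon M_m(J)\to\mathrm{map}_A(\mathbb L,J)$, natural in $J$, with the following properties.*

1. *$\phi_m$ factors through $\mathrm{map}_A(\mathbb L/\mathbb L^{\le m-1},J)$.*
2. *For $J=J_k$, the arity $m$ term of $\phi_m$, evaluated on $t_j^{\otimes m}$, is the $j$th component restricted along the Euler map $(\Lambda_m)_{h\Sigma_m}\to W_m$.*
3. *For $J=J_k$, the $\phi_m$ together induce an isomorphism $\bigoplus_m\pi_*M_m(J)\cong H^{-*}(J)$.*

*Proof.* Put $A_0=\tau_{<q}A$, $A^+=\tau_{\ge q}A$ and $N=\bigoplus_j\nu S^{|t_j|}\otimes A_0$. This sum is also a product, since $|t_j|\to\infty$. By (O3), the derivations dual to the $t_j$ lift to a derivation $D\colon A\to N$. The algebra map $A\to A\oplus N$ and the formula for the cotangent complex of a trivial extension give
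$$\mathbb L\to\bigoplus_m(\Lambda_m\otimes N^{\otimes_Am})_{h\Sigma_m}.$$
The $m$th component vanishes on $\mathbb L^{\le m-1}$, which involves at most $m-1$ factors $N$. On the $m$th filtration quotient it is induced by $D^{\otimes m}$.

Now $A_0^{\otimes_Am}$ is the total cofibre of the $m$-cube formed by the tensor powers of $A^+\to A$. This cube maps to the one with $(A^+)^{\otimes m}$ at the initial vertex and $A$ at all other vertices. The total cofibre of the latter is $S^{\bar\rho}\otimes\mathrm{cofib}((A^+)^{\otimes m}\to A)$. Since $(A^+)^{\otimes m}$ is $mq$-connective, we obtain an equivariant map
$$A_0^{\otimes_Am}\to S^{\bar\rho}\otimes\tau_{<mq}A$$
whose restriction to $A$ is the Euler map.

Project $N^{\otimes m}$ to the summands in which all factors have the same index $j$, and apply this map. Mapping into the $\tau_{<mq}A$-module $J$ and using the Thom isomorphism defines $\phi_m$. Property 1 is clear. Property 2 holds because $D$, viewed only as a map out of $\nu BP$, lifts to $\bigoplus_j\nu S^{|t_j|}\otimes A$.

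For property 3, grade the Gamma complex by the polynomial degree in the $t_j$, which we call weight. Its homology is the sum of the homologies for the single variables. The part of weight $w$ comes from arities at most $w$, as one sees by computing with the augmentation ideal. So $\phi_m$ has no components of weight below $m$, and its component of weight $m$ depends only on its arity $m$ term.

That component is induced by the composite of non-unital $E_\infty$ algebras over $B=BP_*$
$$\Sigma(tB[t])\to\Sigma\,\mathrm{triv}(B)\to\mathrm{triv}(\Sigma B),$$
because the second map induces the Euler maps on cotangent complexes. The composite is an equivalence, since $\mathrm{Tor}^{B[t]}(B,B)$ is exterior on one generator. The $\phi_m$ therefore form a triangular matrix with isomorphisms on the diagonal. By (W1) it is finite in each degree. ∎

**Lemma 3.2.** *Let $p+2\le k<K$, and let $A$ be a $kq$-structure with obstruction $o\in H^2(J_k)$. Then $o=\phi_{p^2}(o_2)+\phi_{p^3}(o_3)$ for some $o_2,o_3$. If $o_2$ is divisible by $v_1$, then $A$ can be altered, without changing its operations of arity less than $p^2$, so that it lifts to a $(kq+1)$-structure.*

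*Proof.* Let $J=BP[kq,(k+p+1)q+1)$. Its length is at most $kq$ and at most $p^2q$. So $o$ lifts to $H^2(J)$ by (O1), and $\phi_{p^2},\phi_{p^3}$ are defined on $J$.

For every layer $J_l$ of $J$ we have $\pi_{-2}M_m(J_l)=0$ unless $m=p^2$ or $p^3$. For $m=1$ this is clear. For $m=p$ it holds because $B\Sigma_p$ has no odd integral cohomology. For $m\ge p^4$ it holds because $lq+2<2p^4-2$. Induction over the layers, using Proposition 3.1(3), shows that
$$\pi_{-2}M_{p^2}(J)\oplus\pi_{-2}M_{p^3}(J)\to H^2(J)$$
is onto. This gives $o_2$ and $o_3$. It also shows that they are cycles for the Atiyah–Hirzebruch differentials of length at most $2p^2-1$.

By (W2), the integral cohomology of $W_{p^s}$ for $s\geq2$ is the kernel of $Q_0$ in mod $p$ cohomology. The first differential is $v_1Q_1$, so $Q_0o_s=Q_1o_s=0$.

The first differential for $BP/(p,v_1)$ is $v_2Q_2$. So the reduction of $o_3$ modulo $v_1$ is killed by $Q_0,Q_1,Q_2$. By (W1) it is an odd-dimensional class on $B(\mathbb Z/p)^3$. The cohomology of this space is the module of differential forms over $\mathbb F_p[a_1,a_2,a_3]$, and $Q_i$ is contraction with $(a_1^{p^i},a_2^{p^i},a_3^{p^i})$. These three vectors are independent over the fraction field, so their common kernel consists of $0$-forms. Hence $o_3$ is divisible by $v_1$.

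If $o_2$ is divisible by $v_1$ too, then (W2) gives $o_s=v_1Q_1Q_0z_s$ for $s=2,3$. The classes $Q_0z_s$ are integral. Therefore $o=\partial\zeta$, where $\partial\colon H^1(J_{k-1})\to H^2(J_k)$ is the connecting map and $\zeta$ lies in the sum of the images of $\phi_{p^2}$ and $\phi_{p^3}$.

Apply (O1) with $d=(k-1)q$ and $d'=kq+1$. It shows that altering $A$ by $\pm\zeta$ removes the obstruction. By Proposition 3.1(1), this does not affect arities below $p^2$. ∎

## 4 Where the obstructions are detected

### 4.1 Coordinates on quotient groups

From now on $V=(\mathbb Z/p)^2$. Let $G$ be the formal group of $BP$, with coordinate $x$ and law $F$. Put $\langle p\rangle(a)=[p](a)/a$ and
$$S_1=BP_*[[a]]/\langle p\rangle(a).$$
The quotient $G'$ of $G$ by the subgroup generated by $a$ has the *norm coordinate* $g(x)=\prod_{i=0}^{p-1}(x+_F[i]a)$. We can write $[p](x)=g(x)h(g(x))$, and we put
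$$S_2=S_1[[b]]/h(g(b)).$$

The two relations reduce to $p$ and $v_1$ modulo $(a,b)$. So the associated graded ring of $S_2$ for the $(a,b)$-adic filtration is
$$\mathbb F_p[v_2,v_3,\dots][a,b].$$
In particular $S_2$ is a domain. It is the quotient of $BP^*BV$ by the elements killed by a product of Euler classes of non-trivial characters. Hence $GL(V)$ acts on $S_2$, and transfers from proper subgroups vanish in it. The norm coordinate $z$ on $G''=G/V$ is invariant.

We write $O(k)$ for elements of $(a,b)^{k(p-1)}$ and say that they have *order* at least $k$. A homomorphism between $p$-typical laws is a formal sum of terms $\alpha_ix^{p^i}$ [Ra, Appendix A2].

**Lemma 4.1.** *Work over a quotient of $S_s$, where $s=1,2$, and let $\mathfrak m=(a)$ or $(a,b)$ respectively. Consider the $p$-typical coordinates $y\equiv x^{p^s}\pmod{\mathfrak m}$ on the quotient group. Expand them as $y=\sum^{F_y}\alpha_ix^{p^i}$, where $F_y$ is the law of $y$. Then*
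$$y\mapsto(\alpha_s-1,\alpha_{s+1},\alpha_{s+2},\dots)$$
*is a bijection onto the sequences in $\mathfrak m$ of the appropriate degrees.*

*Proof.* The $p$-typification of the norm coordinate is one such coordinate. Given one, $\tilde y$, the others are $y=\sum^{F_y}\eta_l\tilde y^{p^l}$, with arbitrary $\eta_0-1,\eta_1,\ldots\in\mathfrak m$. Suppose these elements lie in $\mathfrak m^n$. From $y=\sum^{F_y}\eta_l\tilde\alpha_i^{p^l}x^{p^{i+l}}$ we get
$$\alpha_s\equiv\tilde\alpha_s+\eta_0-1,\qquad\alpha_{s+l}\equiv\tilde\alpha_{s+l}+\eta_l\pmod{\mathfrak m^{n+1}}.\tag{4.1}$$
The claim follows by successive approximation. ∎

A *rule* is such a coordinate on $G'$, up to a scalar. We normalise it as
$$y=\chi x+_{F'}x^p+_{F'}\sum_{j\ge1}{}^{F'}\epsilon_jx^{p^{j+1}}.$$
The $\epsilon_j\in aS_1$ are arbitrary of degree $p|v_j|$, and they determine $\chi$ and the law $F'$. Since $y(a)=0$, we have $\chi=-a^{p-1}(1+\cdots)$. So every element of $S_1$ of degree divisible by $q$ is a power series in $\chi$.

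Let $w\mapsto w'$ be the ring map $S_1\to S_2$ classifying $F'$ and the point $y(b)$. Thus $v_i'\in S_1$ are the parameters of $F'$. Applying the rule a second time gives a coordinate $y_2=y'(y(x))$ on $G''$, whose law $F''$ has parameters $v_i''$. We record $y_2$, up to scalars, in two ways:

- Scale it so that $y_2=\sum\theta_iz^{i+1}$ with $\theta_0=1$, and put $\Theta_j=\theta_{p^j-1}$.
- Scale it so that its expansion in Lemma 4.1 has coefficients $\gamma_i$ with $\gamma_2=1$.

The rule is *symmetric modulo $O(k)$* if $y_2$ is $GL(V)$-invariant up to a scalar modulo $O(k)$. The ring $R_*=MU_*[t_j]$ classifies $p$-typical coordinates strictly isomorphic to a given coordinate. So symmetry is equivalent to invariance of all $\Theta_j$. By Lemma 4.1 it is also equivalent to invariance of all $\gamma_i$ with $i\ge3$.

### 4.2 Power operations

View a rule over $R_*[[a]]/\langle p\rangle$ by means of $BP\to R$. Scale it to have the same derivative as the norm $g_0$ of $x_0$. The pair of coordinates $(g_0,y)$ is classified by a ring map
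$$\Psi\colon R_*\to R_*[[a]]/\langle p\rangle,$$
which extends the power operation on $MU_*$ [Qu, An]. Applying $r\Psi$ to the coefficients of $\Psi(t_j)$, and sending the variable to $g(b)$, repeats this construction for $G'$. Hence
$$r\Psi\Psi(t_j)=\Theta_j.\tag{4.2}$$

A $kq$-structure makes $R[0,kq)$ a commutative algebra over $MU[0,kq)$. We form total power operations using the Thom classes of $MU$. They take values in the homotopy fixed points of truncated mapping spectra. The even integral cohomology of $\mathbb Z/p$ and of $V$ is generated by $a$ and $b$. So for these groups the values lie in the $R$-cohomology of the classifying space, modulo $O(k)$. In particular we obtain a ring map
$$P\colon R_*\to R_*[[a]]/(\langle p\rangle,O(k)).$$

**Lemma 4.2.** *There is a rule with $P\equiv\Psi$ modulo $O(k)$. A given rule has this property if $rP(t_j)\equiv r\Psi(t_j)$ for all $j$.*

*Proof.* On projective spaces $P(x_0)=g_0$, so $P(x)=\sum P(b_i)g_0^{i+1}$. As $rP$ is a ring map, $rP(x)$ is a $p$-typical coordinate on $G'$ modulo $O(k)$, and it reduces to $x^p$ modulo $a$. It is determined by the $rP(t_j)$. Lifting these elements to $aS_1$ gives a rule.

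Up to the unit comparing the two Thom classes, $P(x)$ is the image under $BP\to R$ of the $BP$-valued power operation on $x$. The latter equals $rP(x)$. Hence $P(x)\equiv\sum\Psi(b_i)g_0^{i+1}$. The powers of $g_0$ are linearly independent, because $g_0\equiv x_0^p$ modulo the nilpotent element $a$. So $P(b_i)\equiv\Psi(b_i)$. ∎

### 4.3 The criterion

**Proposition 4.3.** *If $BP$ has a $kq$-structure, then some rule is symmetric modulo $O(k)$. For $k\le K$ the converse holds.*

*Proof.* Given a $kq$-structure, the iterate $PP$ is the restriction to $V$ of the operation for $\Sigma_{p^2}$. It is therefore $GL(V)$-invariant. Lemma 4.2 and (4.2) give the first claim.

Conversely, fix a rule that is symmetric modulo $O(k_0)$, where $k_0\le K$. We construct $kq$-structures with $P\equiv\Psi$ modulo $O(k)$ for all $k\le k_0$. For $k=1$ the homotopy ring structure will do. Suppose we have one for some $k<k_0$.

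*Step 1: removing the obstruction.* If $k\le p+1$ there is none. Otherwise it suffices, by Lemma 3.2, to show that $v_1$ divides $o_2$.

By (O2) and Proposition 3.1(1), the operations of arity less than $p^2$ lift so that the obstruction in arity $p^2$ is the leading term of $\phi_{p^2}(o_2)$. This is the obstruction to extending an equivariant map on $\Pi_{p^2}$ over the cone.

Evaluate it on $t_j^{\otimes p^2}$ and restrict it to $V$ and the Tits building. The building is now the set of the $p+1$ lines $\ell\subset V$. We obtain classes $f_\ell\in H^{kq}(V;BP_*)$, defined up to a common constant. Each line gives a composite of lifted $p$-fold multiplications, and $f_\ell-f_{\ell'}$ is the difference between the composites for $\ell$ and $\ell'$. By Proposition 3.1(2) and (W3):

- $f_\ell-f_{\ell'}$ restricts to zero on every line;
- if all these differences are divisible by $v_1$, so is the $j$th component of $o_2$.

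Let $P$ now denote the operation given by the lifted $p$-fold multiplication. It need not be multiplicative. But it is additive modulo transfers, it is semilinear over $MU$, and it agrees with $\Psi$ modulo $O(k)$.

Write $\Psi(t_j)=\sum w_ia^i$. Up to transfers, $P(t_j)$ differs from this by a multiple of $a^{k(p-1)}$. Since $g(b)\in(a,b)^p$, we get
$$rPP(t_j)\equiv\sum_i rP(w_i)\,g(b)^i\pmod{O(k+1)}.$$
Replacing $P(w_i)$ by $\Psi(w_i)$ matters only for $i=0$. Hence
$$rPP(t_j)\equiv\Theta_j+w\,a^{k(p-1)}\pmod{O(k+1)}$$
for some $w\in BP_*$. The composites for the other lines are the $GL(V)$-translates of this one.

The map from $H^{kq}(V;BP_*)$ to the associated graded ring of $S_2$ is reduction modulo $v_1$. Since $\Theta_j$ is invariant modulo $O(k+1)$, we find
$$f_\ell-f_{\ell'}\equiv\pm w\,(a_\ell^{k(p-1)}-a_{\ell'}^{k(p-1)})\pmod{v_1}.$$
Here $a_\ell$ is a non-zero linear form vanishing on $\ell$. Restriction to $\ell$ gives $w\equiv0$ modulo $(p,v_1)$. So all the differences are divisible by $v_1$.

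*Step 2: correcting the operation.* We now have a $(k+1)q$-structure with $P\equiv\Psi$ modulo $O(k)$. Alter its last layer by a class in the image of $\phi_p$ in $H^1(J_k)$. By (W1) and (W3), $H^{kq+1}(W_p;\mathbb Z_{(p)})$ maps onto $\mathbb F_p\cdot a^{k(p-1)}$. So Proposition 3.1(2) lets us change each $rP(t_j)$ by an arbitrary multiple of $a^{k(p-1)}$. By Lemma 4.2 we can arrange that $P\equiv\Psi$ modulo $O(k+1)$. ∎

## 5 The calculation for $BP$

### 5.1 Formulae

In this section degrees are divided by $q$, so $v_1,v_2,v_3$ have degrees $1$, $p+1$, $p^2+p+1$. An element of $S_2$ of degree $D$ and exact order $k$ has a leading form whose coefficients are polynomials in $v_2,v_3,\dots$ of degree $D+k$.

The leading forms of $\chi$ and $\chi'$ are $-a^{p-1}$ and $-\beta^{p-1}$, where $\beta=b^p-a^{p-1}b$. Their orders are $1$ and $p$. The leading forms of
$$c_0=\chi\chi',\qquad c_1=\chi'+\chi^p$$
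are the Dickson invariants, which generate $\mathbb F_p[a,b]^{GL(V)}$. For degree reasons, $c_0$ and $c_1$ are invariant up to terms whose order is higher by $p+1$.

The series $y'(y(x))$ is a formal $F''$-sum of terms $w\,x^{p^n}$. We call $n$ the level. The coefficients $w$ are as follows.

| level | coefficients |
|---|---|
| $0$ | $c_0$ |
| $1$ | $\chi',\ \chi^p$ |
| $2$ | $1,\ \chi'\epsilon_1,\ \chi^{p^2}\epsilon_1'$ |
| $j+2$, $j\geq1$ | $\epsilon_j',\ \epsilon_j^p,\ \chi'\epsilon_{j+1},\ \chi^{p^{j+2}}\epsilon_{j+1}'$, and $\epsilon_i^{p^{l+1}}\epsilon_l'$ for $i+l=j$ |

To find the $\gamma_i$ we collect the terms of each level and then divide by the coefficient at level $2$. Terms are collected by the formula
$$ux+_Fwx=(u+w)x+_F\sum_{j\ge1}{}^Fs_j(u,w)x^{p^j}.$$
Here $s_j$ is symmetric and homogeneous of degree $p^j$ in $u,w$.

Let $\mu_j/p^j$ be the coefficient of $x^{p^j}$ in the logarithm, and put $C(u,w)=(u^p+w^p-(u+w)^p)/p$. Taking logarithms gives
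$$s_1=v_1C(u,w),\qquad s_2\equiv v_2C(u,w)^p\bmod\mu_2,\qquad s_j\equiv-\mu_ju^{p^j-1}w\bmod w^2.\tag{5.1}$$
We have $\mu_1=v_1$, $\mu_2=pv_2+v_1^{p+1}$, and $\mu_j\in(p^2,pv_1,v_1^{p^2})$ for $j\ge3$. We abbreviate $C=C(\chi',\chi^p)$, an element of order $p^2$.

Let $I=(p,v_1,v_2,\dots)$ and $v_0=p$. Isogenies commute with $[p]$. Modulo $I^2$ this says
$$\sum v_i'(x^p+\chi x)^{p^i}\equiv\chi\sum v_ix^{p^i},\qquad\sum v_i''(x^{p^2}+c_1x^p+c_0x)^{p^i}\equiv c_0\sum v_ix^{p^i}.\tag{5.2}$$

**Lemma 5.1.** *For every rule, the following hold in $S_2$:*
$$\begin{aligned}p&=v_2c_0+O(2p+2),&v_1&=v_2c_1+O(2p+1),\\ v_1'&=v_2\chi+O(p+2),&v_2'&=v_2^p+v_3\chi+O(p+1),\\ v_1''&=v_2^pc_1+v_3c_0+O(2p+1),&v_2''&=v_2^{p^2}+v_3^pc_1+O(p+1).\end{aligned}$$

*Proof.* The monomials in $v_2,v_3,\dots$ have no degrees strictly between $0$ and $p+1$, between $p+1$ and $2p+2$, or between $p^2+p+1$ and $p^2+2p+1$. These gaps account for the error terms.

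For degree reasons, no $v_i''$ with $i\ge1$ has a term linear in $v_2$. So the coefficients of $x^{p^2}$ and $x^p$ in the second identity of (5.2) give the first line.

The first identity of (5.2), together with $y\equiv x^p$ modulo $a$, gives in $S_1$
$$v_i'\equiv v_i^p+v_{i+1}\chi\pmod{\chi^2,\ \chi I^2}.$$
For $i=1,2$, the decomposable monomials that can multiply $\chi$ are divisible by $v_1$. This gives the second line. Applying $w\mapsto w'$ to the same congruences and substituting the second line gives the third. ∎

### 5.2 A symmetric rule

**Proposition 5.2.** *There is a rule which is symmetric modulo $O(K)$.*

*Proof.* We choose all $\epsilon_j$ divisible by $\chi^{2p}$, and $\epsilon_1$ divisible by $\chi^{p^2}$. Then $\epsilon_j'=O(2p^2)$. Put
$$\sigma=v_1''C+\chi'\epsilon_1=O(p^2+p).$$
We collect terms modulo $O(K)$.

- Level $1$ carries $v_1''C$ to level $2$ and $v_2''C^p$ to level $3$.
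- Level $2$ then has coefficient $1+\sigma$, and carries $-\mu_j''\sigma$ to level $j+2$.
- At each higher level, one summand is $O(3p)$ and the others are $O(p^2+p)$. So there are no further carries, and division by $1+\sigma$ has no effect.

Thus, with $\delta$ the Kronecker symbol,
$$\gamma_{j+2}\equiv\epsilon_j'+\epsilon_j^p+\chi'\epsilon_{j+1}-\mu_j''\sigma+\delta_{j1}v_2''C^p\pmod{O(K)}.\tag{5.3}$$
By Lemma 5.1, $\mu_j''\sigma=O(K)$ for $j\ge3$.

*Odd primes.* Take $\epsilon_j=0$ for $j\ne2,3$. As $2p^2\ge K$ and $p^3\ge K$, formula (5.3) becomes $\gamma_{j+2}\equiv\chi'\epsilon_{j+1}-\mu_j''\sigma$. Lemma 5.1 gives $\mu_j''\sigma\equiv n_jc_1C$ for $j=1,2$, where
$$n_1=v_2^{2p}c_1+2v_2^pv_3c_0,\qquad n_2=v_2^{p^2+p+1}c_0.$$
The polynomial $c_1C+c_0^p$ is divisible by $\chi'\chi^{2p}$. Write it as $\chi'\chi^{2p}f$. Substituting $\chi'=c_1-\chi^p$ makes $n_jf$ a polynomial in $v_2,v_3,\chi,c_1$. It is divisible by $v_2^p$ and has degree at most $p-1$ in $c_1$.

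Replace each $v_2c_1$ in $\chi^{2p}n_jf$ by $v_1$, and let $\epsilon_{j+1}\in S_1$ be the result. Then $\gamma_{j+2}\equiv n_jc_0^p$ for $j=1,2$. These elements are invariant modulo $O(K)$, and the higher $\gamma_i$ vanish.

*The prime $2$.* Put $\omega=v_1+v_2\chi^2$, so that $\omega=v_2\chi'+O(5)$ and $\omega'=v_2\chi+O(4)$. Take
$$\epsilon_1=v_2^2\chi^4,\qquad\epsilon_2=(v_2^3\chi^4+v_2v_3\chi^5)\omega,$$
$$\epsilon_3=v_1v_2^6\chi^5+v_1v_2^3v_3\chi^4\omega,\qquad\epsilon_4=v_2^7v_3^2\chi^6\omega,$$
and $\epsilon_j=0$ for $j\ge5$. Then
$$\sigma=v_2^2c_0^2+v_3c_0^2\chi+O(9),\qquad\mu_2''=v_2^5c_0+O(5).$$
All terms of (5.3) are $O(8)$, and $2=O(3)$, so signs are irrelevant. The terms that are non-zero modulo $O(11)$ are these:
$$\begin{aligned}\epsilon_1'+\epsilon_1^2&\equiv v_2^4c_1^4+v_3^2\chi^2\chi'^4,&\chi'\epsilon_2&\equiv(v_2^4\chi^4+v_2^2v_3\chi^5)\chi'^2,\\ v_1''\sigma&\equiv v_2^4c_0^2c_1+v_2^2v_3\chi^5\chi'^2+v_3^2c_0^3\chi,&v_2''C^2&\equiv(v_2^4+v_3^2c_1)\chi^4\chi'^2,\\ \epsilon_2'&\equiv(v_2^7\chi+v_2^5v_3\chi^2)\chi'^4,&\chi'\epsilon_3&\equiv v_2^7c_1\chi^5\chi'+v_2^5v_3c_1\chi^4\chi'^2,\\ \mu_2''\sigma&\equiv v_2^7c_0^3+v_2^5v_3c_0^3\chi,&&\\ \epsilon_3'&\equiv v_2^8v_3^2\chi^2\chi'^4,&\chi'\epsilon_4&\equiv v_2^8v_3^2\chi^6\chi'^2.\end{aligned}$$
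Adding them gives
$$\gamma_3\equiv v_2^4(c_1^4+c_0^2c_1)+v_3^2c_0^2c_1^2,\qquad\gamma_4\equiv v_2^7c_0c_1^3+v_2^5v_3c_0^2c_1^2,\qquad\gamma_5\equiv v_2^8v_3^2c_0^2c_1^2,$$
and $\gamma_i\equiv0$ for $i\ge6$. These are invariant modulo $O(11)$. ∎

### 5.3 The obstruction

First let $p$ be odd, and put $\bar S=S_2/(v_2,v_3^3,v_4,v_5,\dots)$. In this ring $p$ and all elements of positive degree are divisible by $v_3$, and elements of degree greater than $2(p^2+p+1)$ vanish. In degree $p^2$, the multiples of $v_3^2$ are the elements $v_3^2f$ with $f$ a form of order $K$.

Consider the ideal
$$\mathfrak b=(a^{(p+3)(p-1)},\beta^{p^2})\subset\mathbb F_p[a,b].$$
Among the monomials in $\chi,\chi'$ of order $K$, only $\chi^{p+2}\chi'^{p+1}$ lies outside $\mathfrak b$. The invariant forms of order $K$ are the multiples of $c_0^2c_1^p$, and these lie in $\mathfrak b$. Call $v_3^2f$ *negligible* if $f\in\mathfrak b$.

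**Proposition 5.3.** *For odd $p$ and every rule, the image of $\Theta_1$ in $\bar S$ is the sum of an invariant element, a negligible element, and $v_3^2\chi^{p+2}\chi'^{p+1}$. In particular it is not invariant.*

*Proof.* In $\bar S$ we have $v_i''=0$ for $i\ge2$, by degree. The coefficients of $x^{p^3},x^{p^2},x^p$ in (5.2) then give, modulo $v_3^2$,
$$v_1''\equiv v_3c_0,\qquad p\equiv-v_3c_0c_1^p,\qquad v_1\equiv v_3(c_0^p-c_1^{p+1}).$$
Since $c_1^{p+1}-c_0^p$ has leading form $\chi'^{p+1}+\chi^{p^2}\chi'+\chi^{p^2+p}$, the element $v_1v_3\chi^2\chi'$ is negligible.

Put $\sigma=v_1''C+\chi'\epsilon_1+\chi^{p^2}\epsilon_1'$. Collecting terms with (5.1) gives
$$\gamma_0=\frac{c_0}{1+\sigma},\qquad\gamma_3=\frac{\epsilon_1'+\chi'\epsilon_2-v_1''\sigma}{1+\sigma},\qquad\gamma_i=0\quad(i\ge4).$$

An element of $S_1$ of degree $p$, such as $\epsilon_1$ or $v_1'$, is a multiple of $v_3\chi^{p^2+1}$ modulo $v_3^2$. So, up to negligible terms,
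$$-v_1''\sigma=-v_3^2c_0^2C=v_3^2\chi^{p+2}\chi'^{p+1}.$$

The only monomials of $\epsilon_1$ that contribute to $\epsilon_1'$ are $v_2\chi$, $v_1v_2\chi^2$ and $v_2^2\chi^{p+2}$. The others have three factors $v_i$, or acquire order greater than $K$. The second and third contribute negligible terms. So, up to negligible terms, $\epsilon_1'+\chi'\epsilon_2=\chi'w$ with $w\in S_1$ of degree $p^2+p$.

In $\bar S$, such a $w$ is a $\mathbb Z_{(p)}$-linear combination of $v_3\chi$, $v_1v_3\chi^2$ and $v_3^2\chi^{p^2+p+2}$. The last two again give negligible terms. Hence, for some $\kappa\in\mathbb Z_{(p)}$,
$$\gamma_3=\kappa v_3\gamma_0+v_3^2\chi^{p+2}\chi'^{p+1}+\text{negligible}.\tag{5.4}$$

Let $e$ be the product of the Euler classes of the non-trivial characters of $V$. It is invariant and congruent to $\gamma_0$ modulo $v_3$. Lemma 4.1 provides a unique, hence invariant, coordinate $\tilde y$ on $G''$ over $\bar S$ with
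$$\tilde\gamma_2=1,\qquad\tilde\gamma_3=\kappa v_3e,\qquad\tilde\gamma_i=0\quad(i\ge4).$$
By (5.4) and Lemma 4.1, $y_2\equiv\tilde y$ modulo $v_3^2$. Thus $v_3\gamma_0=v_3\tilde\gamma_0$ is invariant.

The difference $\gamma_3-\tilde\gamma_3$ has order $K$, and elements of degree $p^2$ and higher order vanish. So (4.1) gives $\Theta_1=\tilde\Theta_1+\gamma_3-\tilde\gamma_3$, where $\tilde\Theta_1$ is the corresponding invariant coefficient of $\tilde y$. The claim now follows from (5.4). ∎

**Proposition 5.4.** *For $p=2$, no rule is symmetric modulo $O(12)$.*

*Proof.* Work in $S_2/(v_2,v_3,v_4^2,v_5,\dots)$. Here a product of two elements of $I$ vanishes, so
$$\gamma_3=\epsilon_1'+\chi'\epsilon_2+\chi^8\epsilon_2'+v_2''C^2.$$
The coefficient of $x^{16}$ in (5.2) gives $v_2''=v_4c_0$. So the last summand is $v_4\chi^5\chi'^3$.

Only the monomials $v_2\chi,v_3\chi^5$ of $\epsilon_1$ and $v_3\chi,v_4\chi^9$ of $\epsilon_2$ can contribute to the other summands. For degree reasons $v_2'$ and $v_3'$ are multiples of $v_4\chi^9$ and $v_4\chi$. So the first three summands are combinations of $v_4\chi^9\chi'$ and $v_4\chi\chi'^5$.

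The invariant forms of order $11$ are spanned by
$$c_0c_1^4=\chi\chi'^5+\chi^9\chi',\qquad c_0^3c_1=\chi^3\chi'^4+\chi^5\chi'^3.$$
Since $\gamma_3$ contains $\chi^5\chi'^3$ but not $\chi^3\chi'^4$, it is not invariant modulo $O(12)$. ∎

### 5.4 Proof of Theorem 1.1

Propositions 4.3 and 5.2 give a $Kq$-structure, and hence a $(Kq+2)$-stage structure.

A $(Kq+3)$-stage structure would give a $(Kq+1)$-structure, and therefore a $(K+1)q$-structure. By Proposition 4.3, some rule would be symmetric modulo $O(K+1)$. This contradicts Proposition 5.3 for odd $p$ and Proposition 5.4 for $p=2$. ∎

## 6 Little cubes and truncated spectra

We now prove Theorem 1.2. Let $p$ be odd. Degrees have their usual meaning again, and (co)homology has coefficients in $\mathbb F_p$.

Let $\mathcal C$ be the little $(2p+5)$-cubes operad, and put
$$Z_j=\mathcal C(j)/\Sigma_j,\qquad Y=\mathcal C(p)\times_{\Sigma_p}Z_p^p.$$
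Since $2p+5$ is odd, Cohen's calculations [Co] give the following.

**(C1)** $H_*Z_j\to H_*B\Sigma_j$ is injective. For $j=p$ its image is the part of degree at most $(p+2)q$.

**(C2)** The composition map $Y\to Z_{p^2}$ is surjective in homology.

**(C3)** $H^i\mathcal C(p)$ vanishes for $i>(p+2)q$. It is a projective $\mathbb F_p[\Sigma_p]$-module for $0<i<(p+2)q$.

*Proof of Theorem 1.2.* Suppose that $E=\tau_{\le2|v_3|}BP$ is an $E_{2p+6}$ ring spectrum. As in Section 2, we may assume that its homotopy ring structure is the standard one. Replace $R$ by $\tau_{\le2|v_3|}(MU\wedge E)$.

The extra cube coordinate makes the multiplication a map of $\mathcal C$-algebras. It also makes the map from $\mathcal C(p)$ to the space of $p$ little $(2p+6)$-cubes nullhomotopic. So the operation $P$ with values in $R^*(-\times Z_p)$ is multiplicative, and it is additive up to transfers of $p$-fold products. The proof of Lemma 4.2 now yields a rule with $P\equiv\Psi$ modulo transfers, $O(p+3)$, and coefficients of degree greater than $2|v_3|$.

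Let $\xi\in MU^q(B\Sigma_p)$ be the Euler class of $\bar\rho\otimes\mathbb C$. Let $\xi'$ be its external $p$th power on $B(\Sigma_p\wr\Sigma_p)$. On $V$ they have the same leading forms as $\chi$ and $\chi'$. Their product is the restriction of the Euler class $e$ on $B\Sigma_{p^2}$.

Write $\Psi(t_1)=\sum w_i\xi^i$ in such a way that the terms with $i\le p+2$ give $P(t_1)$. Then $w_0=t_1^p$. Choose series $\hat w_i(\xi)$ over $BP_*$ representing $r\Psi(w_i)$, with $\hat w_0$ a $p$th power. By (4.2), the series $\sum\hat w_i(\xi)\xi'^i$ represents $\Theta_1$.

Discard the terms involving $v_2,v_4,v_5,\dots$ and those with three factors $v_i$. This removes $\hat w_0$. For degree reasons, what remains is
$$\kappa v_3e+\kappa'v_1v_3\xi^2\xi'+v_3^2f(\xi,\xi')$$
for some scalars $\kappa,\kappa'$ and a form $f$ of order $K$. The first term is invariant and the second is negligible. So Proposition 5.3 shows that
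$$f\notin\mathfrak b.\tag{6.1}$$

Let $\mathbf k=\tau_{\le2|v_3|}k(3)$, where $k(3)$ is connective Morava $K$-theory. Let $u\in\mathbf k^{-p^2q}(Z_{p^2})$ be the image under $r$ of the total $p^2$th power of $t_1$. Its restriction to $Y$ is the image of the external $p$th power of $P(t_1)$.

The mixed terms of that power are $p$-fold products of coefficients of positive degree, so they vanish in $\mathbf k$-theory. The transfer class $\langle p\rangle$ becomes a multiple of $\xi^{p^2+p+1}$, which vanishes on $Z_p$. Therefore
$$u|_Y=\kappa v_3e+v_3^2f.$$

For every space $Z$, the Postnikov tower of $\mathbf k$ gives an exact sequence
$$H^{(p+1)q-1}Z\xrightarrow{Q_3}H^{Kq}Z\xrightarrow{v_3^2}\mathbf k^{-p^2q}Z\to H^{(p+1)q}Z.$$
By (C2), the image of $u-\kappa v_3e$ in the last group is zero. So $u-\kappa v_3e=v_3^2\tilde f$ for some $\tilde f$, and by (C1) the class $\tilde f$ extends to $B\Sigma_{p^2}$. On $Y$ we then have $f-\tilde f=Q_3w$ for some $w\in H^{(p+1)q-1}Y$.

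Projective $\mathbb F_p[\Sigma_p]$-modules are injective, so the modules in (C3) split off the cochain complex of $\mathcal C(p)$. Together with (C1), this shows that $w$ is the sum of a class from $B(\Sigma_p\wr\Sigma_p)$ and a transfer from $\mathcal C(p)\times Z_p^p$. The operation $Q_3$ vanishes on each factor of this product for dimension reasons, so it kills the transfer. We may therefore assume that $w$ comes from $B(\Sigma_p\wr\Sigma_p)$.

Thus $f-\tilde f-Q_3w$ is a class in $H^{Kq}(B(\Sigma_p\wr\Sigma_p))$ which vanishes on $Y$. This group is spanned by the monomials $\xi^i\xi'^j$ and by transfers from $\Sigma_p^p$. By (C1), the standard homology class
$$e_{(p+2)q}\otimes e_{(p+1)q}^{\otimes p}$$
comes from $Y$. It detects the coefficient of $\xi^{p+2}\xi'^{p+1}$ and is zero on the other spanning elements. Hence the restriction of $f-\tilde f-Q_3w$ to $V$ lies in $\mathfrak b$.

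The restriction of $\tilde f$ is an invariant form of order $K$, so it lies in $\mathfrak b$. The restriction of $Q_3w$ lies in $(a^{p^3},b^{p^3})$. This ideal is contained in $\mathfrak b$, because
$$b^{p^3}=\beta^{p^2}+a^{p^2(p-1)}b^{p^2}.$$
So $f\in\mathfrak b$, contradicting (6.1).

Finally, $2|v_3|=4(p^3-1)<|v_4|$. So $E$ is also a Postnikov section of every form of $BP\langle m\rangle$ with $m\ge3$, and Postnikov sections of connective $E_n$ rings are $E_n$ rings. ∎

**Remark 6.1.** On a class of degree $2p-2$, the homology class used above corresponds to the Adem relation $Q^{2p^2+1}Q^{2p}=0$. The inner operation $Q^{2p}$ is the one with which Richter [Ri, §7] restricts the ways in which $BP$ could be a Thom spectrum.
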